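\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{exa}[theorem]{Example}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZB}{\mathbf{Z}}
\newcommand{\CB}{\mathbf{C}}
\newcommand{\EB}{\mathbf{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\fpr}{\mathrm{fpr}}
\newcommand{\sX}{\mathsf{X}}
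\newcommand{\sY}{\mathsf{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Ideals in Modular Group Algebras of Locally Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every field $K$ of positive characteristic, we determine the locally finite groups $G$ for which the augmentation ideal is the only non-zero proper ideal of $KG$. Together with the case of characteristic zero, completed by Leinen and Puglisi, this answers a question of Kaplansky for locally finite groups over all fields. The main tool is a character bound for arbitrary finite groups with a simple classical quotient, which we prove by the random walk method of Larsen and Tiep.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a non-trivial group and $K$ a field. The group algebra $KG$ has three evident two-sided ideals: $0$, $KG$, and the augmentation ideal $\omega(KG)$. We call $KG$ \emph{almost simple} if it has no others. This forces $G$ to be simple, and for finite $G$ it happens only when $|G|=\mathrm{char}\,K=2$. Kaplansky \cite{Ka} asked for which $G$ and $K$ the algebra $KG$ is almost simple. This paper answers his question for locally finite groups over fields of positive characteristic.

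The answer involves two standard notions. A group is \emph{finitary} if it has a faithful linear representation in which $g-1$ has finite rank for every $g$. By work of Belyaev, Borovik, Hartley--Shute, Thomas, and Hall (see \cite{Ha}), an infinite simple locally finite finitary group is an alternating group, a group of Lie type over an infinite locally finite field, or an infinite-dimensional finitary classical group over a locally finite field. A \emph{Kegel cover} of $G$ is a family of pairs $(H,J)$, with $H\le G$ finite and $J$ a maximal normal subgroup of $H$, such that each finite $F\le G$ satisfies $F\le H$ and $F\cap J=1$ for some pair. We then say that $F$ \emph{embeds in the factor} $H/J$. Every infinite simple locally finite group has a Kegel cover (see \cite{Me}). We prove:

\begin{theorema}\label{main}
Let $K$ be a field of characteristic $\ell>0$ and $G$ an infinite locally finite group. Then $KG$ is almost simple if and only if $G$ is simple and one of the following holds.
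\begin{enumerate}[\rm(i)]
\item $G$ is a group of Lie type or a finitary classical group over an infinite locally finite field of characteristic different from $\ell$.
\item $G$ is not finitary, and it has a Kegel cover all of whose factors are classical groups of characteristic different from $\ell$.
\end{enumerate}
\end{theorema}

Delcroix and Meierfrankenfeld \cite{DM} divide the non-finitary simple locally finite groups into disjoint types. A group is of \emph{$1$-type} if every Kegel cover has an alternating factor, and of \emph{$p$-type} if every Kegel cover has a classical factor of characteristic $p$. The remaining groups, of \emph{$\infty$-type}, have Kegel covers with factors in any prescribed class of finite simple groups in which all finite groups embed. Thus (ii) says that $G$ is of $\infty$-type, or of $p$-type with $p\ne\ell$.

The first infinite examples of almost simple group algebras, given by universal and algebraically closed groups, are due to Bonvallet, Hartley, Passman, and Smith \cite{BHPS}. Zalesskii began a systematic study of the locally finite case in characteristic zero; see the survey \cite{Za} and his papers with Hartley \cite{HZ1,HZ2}. Leinen and Puglisi \cite{LP} supplied the last step of the answer in characteristic zero by showing that groups of $1$-type always have a fourth ideal. In positive characteristic we know only of results for particular groups, such as those in \cite{BHPS} and the work of Baranov and Kleshchev \cite{BK} on the finitary symmetric and alternating groups. The group algebras of finite subgroups are then no longer semisimple, and characters do not decide whether an element of $KG$ annihilates a module. The answer also changes, since groups of $\ell$-type acquire new ideals.

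\smallskip
The main step is a statement about finite groups. For an element $g$ of a simple classical group, the \emph{support} $\supp(g)$ is the minimum of $\mathrm{rank}(\tilde g-\lambda)$, where $\tilde g$ is a lift of $g$ to the natural module and $\lambda$ runs over the algebraic closure of the ground field.

\begin{theorema}\label{indep}
For every $N$ there exists $s_0$ with the following property. Let $\pi$ be a homomorphism from a finite group $X$ onto a simple classical group $S$ of characteristic $p$. Let $F\le S$ be a perfect subgroup of order at most $N$ whose non-trivial elements have support at least $s_0$, and choose $g_f\in\pi^{-1}(f)$ for $f\in F$. If $\mathrm{char}\,K\neq p$ and $M$ is a $KX$-module whose kernel lies in $\Ker\,\pi$, then the $g_f$ act on $M$ as linearly independent operators.
\end{theorema}

Nothing is assumed about $\Ker\,\pi$, which is essential because the subgroups $J$ in a Kegel cover can be very complicated. We control $\Ker\,\pi$ by a bound for ordinary characters.

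\begin{theorema}\label{char}
There exist absolute constants $\gamma>0$ and $n_0$ with the following property. Let $\pi$ be a homomorphism from a finite group $X$ onto a simple classical group whose natural module has dimension at least $n_0$, and let $g\in X$. If $\chi\in\Irr(X)$ and $\Ker\,\chi\le\Ker\,\pi$, then
$$\frac{|\chi(g)|}{\chi(1)}\le 2^{-\gamma\cdot\supp(\pi(g))}.$$
The same bound holds for the proportion of points fixed by $g$ in any transitive $X$-set whose kernel lies in $\Ker\,\pi$.
\end{theorema}

For quasisimple $X$, the character bound is due to Larsen and Tiep \cite[Corollary 5.6]{LT}, and we use their results as input.

\smallskip
We also take our strategy from \cite{LT}: a power of a character ratio is an average over products of random conjugates, so a mixing theorem reduces a bound at one element to a bound at typical elements. Here the walk need not mix in $X$. However, a walk that alternates between conjugates of $g^{-1}$ and of $g$ lands in the least normal subgroup that maps onto $S$, and it does mix in $S$. Typical elements of that subgroup can be treated by Clifford theory, in the manner of Feit and Tits \cite{FT}. The resulting bound for permutation actions, applied to systems of imprimitivity and to sets of weights, is what carries over to modular representations. The classification of finite simple groups is used throughout.

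\smallskip
Section 2 contains the mixing lemma and its structural consequences, and section 3 deduces Theorem \ref{char}. In section 4 we prove Theorem \ref{indep}, together with a substitute for it in characteristic $p$. Section 5 treats groups of bounded rank over large fields. Theorem \ref{main} is proved in section 6, and section 7 records some consequences.

\section{Probabilistic lemmas}

The aim of this section is Lemma \ref{rank}, which says that an element with large support in a classical quotient has a large commutator space in every representation that sees this quotient.

We write $g^x=x^{-1}gx$ and $[g,x]=g^{-1}g^x$. In sections 2--4, $S$ is a simple classical group of characteristic $p$ with natural module $V=\F_Q^n$. We assume $n\ge n_0$, where the absolute constant $n_0$ will be enlarged finitely many times. We use \cite{KL} for standard facts about $S$; in particular, its Schur multiplier has order prime to $p$. By \cite[Theorem 5.5]{LT} and \cite{LSe}, there is an absolute constant $\sigma>0$ such that every non-trivial irreducible character $\chi$ of a quasisimple cover of $S$ satisfies
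\begin{equation}\label{LT}
\frac{|\chi(g)|}{\chi(1)}\le\chi(1)^{-\sigma\cdot\supp(g)/n},\qquad \chi(1)\ge 2^{n/3}.
\end{equation}
By \cite[Theorem 1.1]{LiSh}, we may also assume that $\sum_{1\ne\chi\in\Irr(S)}\chi(1)^{-2}\le 1/2$.

\begin{lem}\label{mix}
There is an absolute constant $C$ such that, for each $g\in S$ of support $s\ge1$, some positive integer $b\le Cn/s$ has the following properties.
\begin{enumerate}[\rm(i)]
\item If $\sX_i,\sY_i$ are independent and uniform on $S$, then $\prod_{i=1}^b(g^{-1})^{\sX_i}g^{\sY_i}$ has support less than $n/10$ with probability at most $2^{-n}$.
\item $S$ is generated by $4b$ conjugates of $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $b=\lceil 2n/\sigma s\rceil$. By the Frobenius formula, the product equals $h$ with probability
$$\frac1{|S|}\sum_{\chi\in\Irr(S)}\frac{|\chi(g)|^{2b}\,\overline\chi(h)}{\chi(1)^{2b-1}}.$$
By \eqref{LT}, the term of a non-trivial $\chi$ has absolute value at most $\chi(1)^{-2}$. So the probability lies between $1/(2|S|)$ and $3/(2|S|)$. Since $S$ is generated by two elements, (ii) follows.

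An element of support less than $n/10$ is represented by a matrix $1+A$ over $\F_Q$ with $\mathrm{rank}\,A<n/10$. There are at most $Q^{n^2/5}$ such matrices, while $|S|\ge Q^{2n^2/5}$. This gives (i).
\end{proof}

\begin{lem}\label{rank}
There is an absolute constant $c>0$ with the following property. Let $X$ be finite, $\pi\colon X\to S$ surjective, and $g\in X$. If $X$ acts linearly on a vector space $U$ over any field, with kernel contained in $\Ker\,\pi$, then $\dim[U,g]\ge c\cdot\supp(\pi(g))$. If $X$ acts on a finite set with kernel contained in $\Ker\,\pi$, then $g$ moves at least $c\cdot\supp(\pi(g))$ points.
\end{lem}

\begin{proof}
The second claim follows from the first, applied to the permutation module. For the first, we may assume that $s:=\supp(\pi(g))\ge1$ and that $\dim[U,g]$ is finite. By Lemma \ref{mix}, some $4b$ conjugates of $g$ generate a subgroup $Y$ with $\pi(Y)=S$. The space $[U,Y]$ has dimension $d\le 4b\dim[U,g]$. The kernel of $Y$ on $[U,Y]$ acts on $U$ as an abelian group, so its image in $S$ is abelian and normal, hence trivial. Thus $S$ is a section of $\GL([U,Y])$.

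Choose $t\in\{2,3\}$ different from the characteristic of $U$. A finite $t$-subgroup of $\GL([U,Y])$ is monomial over the algebraic closure. Its diagonal subgroup and its image in $\mathsf S_d$ are each generated by at most $d$ elements. On the other hand, $\mathsf A_m$ with $m=\lfloor n/2\rfloor-1$ is a section of $S$, so $S$ has an elementary abelian $t$-section of rank at least $n/10$. Hence $2d\ge n/10$, and $\dim[U,g]\ge s/80C$.
\end{proof}

Let $X$ be finite and $\pi\colon X\to S$ surjective. If two normal subgroups of $X$ map onto $S$, so does their commutator. Hence there is a least normal subgroup $T=T(X)$ mapping onto $S$. It is perfect, and each normal subgroup of $X$ either contains $T$ or lies in $\Ker\,\pi$. Since $T(T)$ is normal in $X$, it equals $T$. So every proper normal subgroup of $T$ lies in $\Ker\,\pi$, and $T(B)=T$ whenever $T\le B\le X$.

A simple module, or its character, is \emph{quasiprimitive} if its restriction to every normal subgroup is homogeneous.

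\begin{lem}\label{three}
In this notation, suppose that $X$ has a faithful quasiprimitive module over an algebraically closed field $K$, and let $Z=\ZB(X)$. Then one of the following holds.
\begin{enumerate}[\rm(a)]
\item $T$ is quasisimple.
\item There is $R\lhd X$ with $\ZB(R)=Z$ such that $R/Z$ is an elementary abelian $r$-group, $r\ne\mathrm{char}\,K$, on which $T$ acts non-trivially.
\item There is $R\lhd X$ which is a central product of quasisimple groups $L_1,\ldots,L_t$, and $T$ permutes the $L_i$ non-trivially.
\end{enumerate}
\end{lem}

\begin{proof}
Every abelian normal subgroup of $X$ acts by scalars and so lies in $Z$. Let $R/Z$ be a minimal normal subgroup of $X/Z$ contained in $TZ/Z$. Then $R$ is non-abelian, and $\ZB(R)=Z$.

Suppose that $R/Z$ is an elementary abelian $r$-group. Non-trivial commutators in $R$ are scalars of order $r$, so $r\ne\mathrm{char}\,K$. If $[R,T]\le Z$, then $[R,T]=1$ by the three subgroups lemma, as $T$ is perfect. Since $R\le TZ$, this would make $R$ abelian. So (b) holds.

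Otherwise $[R,R]\le T$ is a central product of quasisimple groups $L_i$. If (c) fails for this group, then $T$ normalizes $L_1$, and $T=L_1\CB_T(L_1)$ by the Schreier conjecture. The proper normal subgroup $\CB_T(L_1)$ of $T$ lies in $\Ker\,\pi$. So $L_1$ maps onto $S$, whence $T=L_1$.
\end{proof}

\section{Character bounds for extensions of classical groups}

We prove Theorem \ref{char} in two stages: first for elements of $T$ whose support is at least $n/10$, and then for all elements by means of the random walk. The next inequality replaces the identity \cite[Lemma 3.2]{LT}. It allows reducible characters, and conjugation by a subgroup only.

\begin{lem}\label{average}
Let $\chi$ be any character of a finite group $X$, and let $\tau=\chi/\chi(1)$. Let $g\in X$, and let $\sX_i,\sY_i$ be independent and uniform on a subgroup $D$. Then for all $b\ge1$,
$$|\tau(g)|^{2b}\le\EB\Bigl[\tau\Bigl(\prod_{i=1}^b(g^{-1})^{\sX_i}g^{\sY_i}\Bigr)\Bigr].$$
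In particular, $|\tau(g)|^2\le\EB[\tau([g,\sX_1])]$.
\end{lem}

\begin{proof}
Let $\rho$ be a unitary representation affording $\chi$, let $\mathrm{tr}$ be the normalized trace, and put $A=\EB[\rho(g^{\sX_1})]$. The right-hand side is
$$\mathrm{tr}((A^*A)^b)\ge(\mathrm{tr}\,A^*A)^b\ge|\mathrm{tr}\,A|^{2b}=|\tau(g)|^{2b},$$
by the Jensen and Cauchy--Schwarz inequalities.
\end{proof}

Write $\fpr(y,\Omega)$ for the proportion of points of $\Omega$ fixed by $y$.

\begin{prop}\label{typical}
There is an absolute constant $c_2>0$ with the following property. Let $T=T(X)$, and let $y\in T$ satisfy $\supp(\pi(y))\ge n/10$. Then $|\chi(y)|/\chi(1)\le2^{-c_2n}$ for all non-trivial $\chi\in\Irr(T)$, and $\fpr(y,\Omega)\le2^{-c_2n}$ for all transitive $T$-sets with $|\Omega|>1$.
\end{prop}

\begin{proof}
(i) Put $c_1=\min(\sigma,c,1)/30$. We first show that if $\chi\ne 1$ is quasiprimitive, then
\begin{equation}\label{qp}
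|\chi(y)|/\chi(1)\le2^{-c_1n},\qquad\chi(1)\ge2^{c_1n}.
\end{equation}
We may assume that $\chi$ is faithful and apply Lemma \ref{three} to $T$. Write $\tau=\chi/\chi(1)$. In case (a), we use \eqref{LT}.

In case (b), let $U=R/Z$. Each $x\in R\smallsetminus Z$ is conjugate to $xz$ for some non-trivial scalar $z$, so $\chi$ vanishes on $R\smallsetminus Z$. Hence $\chi(1)^2\ge|U|$. Lemma \ref{average} with $D=R$ gives
$$|\tau(y)|^2\le|\CB_U(y)|/|U|=|[U,y]|^{-1},$$
and $|[U,y]|\ge2^{cn/10}$ by Lemma \ref{rank}.

In case (c), $y$ moves at least $cn/10$ of the $L_i$, by Lemma \ref{rank}. Taking alternate terms in each cycle, we find a set of $k\ge cn/30$ of them which is disjoint from its image under $y$. Let $D$ be their product. Since $\chi|_R$ is homogeneous and faithful, $\chi|_D$ is a multiple of an irreducible character $\theta$ of degree at least $2^k$. For $x\in D$, the tensor decomposition of $\chi|_R$ gives
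$$\tau([y,x])=\tau((x^{-1})^yx)=|\theta(x)|^2/\theta(1)^2.$$
By Lemma \ref{average}, $|\tau(y)|\le1/\theta(1)\le2^{-k}$. This proves \eqref{qp}.

\smallskip
(ii) Among transitive $T$-sets with more than one point, choose $\Omega$ to maximize
$$\mu(\Omega):=\fpr(y,\Omega)+2/|\Omega|.$$
Passing to a system of blocks increases $\mu$, so the image $\bar T$ of $T$ is primitive on $\Omega$.

If $\bar T$ has an abelian minimal normal subgroup $U$, then $U$ is regular and self-centralizing, and $U\ne\bar T$. Both $\fpr(y,\Omega)$ and $1/|\Omega|$ are at most $|[U,y]|^{-1}$, so $\mu(\Omega)\le3\cdot2^{-cn/10}$ by Lemma \ref{rank}.

Otherwise, choose a non-trivial constituent $\chi$ of the permutation character with
$$|\chi(y)|/\chi(1)\ge\fpr(y,\Omega)-1/|\Omega|.$$
Let $1\ne R\lhd\bar T$. Then $R$ contains a perfect minimal normal subgroup of $\bar T$, which is transitive and so has no fixed vectors in $\chi$. Hence the constituents of $\chi|_R$ have degree at least $2$. If $\chi|_R$ were not homogeneous, the set $\Omega'$ of its homogeneous components would satisfy $1<|\Omega'|<|\Omega|/2$ and $\fpr(y,\Omega')\ge|\chi(y)|/\chi(1)$. This would give $\mu(\Omega')>\mu(\Omega)$. So $\chi$ is quasiprimitive, and $\mu(\Omega)\le4\cdot2^{-c_1n}$ by \eqref{qp}.

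The claim for $T$-sets follows, with $c_2=c_1/2$. Finally, a character which is not quasiprimitive is induced from a proper subgroup, and its ratio at $y$ is at most the fixed point ratio on the cosets of that subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
Let $\tau$ be the normalized irreducible character or permutation character in question. The normal subgroup $T$ acts non-trivially, so it has no fixed vector in the first case and no fixed point in the second. By Proposition \ref{typical}, $|\tau(y)|\le2^{-c_2n}$ for all $y\in T$ with $\supp(\pi(y))\ge n/10$.

We may assume $s:=\supp(\pi(g))\ge1$. Apply Lemma \ref{average} with $D=T$ and with $b$ as in Lemma \ref{mix}. The random product lies in $T$, and its image in $S$ has the distribution considered in Lemma \ref{mix}(i). Therefore
$$|\tau(g)|^{2b}\le2^{-c_2n}+2^{-n}\le2^{-c_2n/2}.$$
As $b\le Cn/s$, we can take $\gamma=c_2/4C$.
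\end{proof}

\section{Linear relations among elements with large support}

In this section $K$ is algebraically closed, $\pi\colon X\to S$ is surjective, and $T=T(X)$. We put $T_0=[T,T\cap\Ker\,\pi]$, so that $T_0\lhd X$ and $T/T_0$ is a quasisimple cover of $S$. Proposition \ref{reduce} shows that, in any characteristic, a short linear relation on a simple module forces $T_0$ to act trivially. The remaining modules are then studied by restriction to an abelian $p$-subgroup.

We use Warning's theorem \cite[Theorem 6.11]{LN}: if a system of polynomial equations in $m$ variables over $\F_q$ has a solution, and the degrees sum to $d$, then it has at least $q^{m-d}$ solutions.

\begin{lem}\label{weight}
Suppose that $\sum_ia_ig_i$ annihilates a $KX$-module $M$, where $a_i\in K$, $g_i\in X$, and $g_1=1$. Let $D\le X$ be abelian of order invertible in $K$, and let $\lambda$ be a linear character of $D$ occurring in $M$. If for each $i>1$ there is $d\in D$ with $d^{g_i}\in D$ and $\lambda(d^{g_i})\ne\lambda(d)$, then $a_1=0$.
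\end{lem}

\begin{proof}
Let $e\in KD$ be the idempotent of $\lambda$, and let $0\ne v\in eM$. With $i$ and $d$ as stated, $\lambda(d)eg_iv=edg_iv=\lambda(d^{g_i})eg_iv$. So $eg_iv=0$ for $i>1$, and $a_1v=0$.
\end{proof}

\begin{prop}\label{reduce}
For every $N$ there exists $s_0$ with the following property. Suppose that at most $N$ elements $g_i\in X$ satisfy $\supp(\pi(g_i^{-1}g_j))\ge s_0$ for $i\ne j$ and act as linearly dependent operators on a simple $KX$-module $M$. Then $T_0$ acts trivially on $M$.
\end{prop}

\begin{proof}
After translating and renumbering, we have a relation $\sum a_ig_i=0$ on $M$ with $g_1=1$ and $a_1\ne0$. We may assume that $T$ acts non-trivially. Write $M=\mathrm{Ind}_B^XM_0$ with $B$ minimal, so that $M_0$ is quasiprimitive by Clifford's theorem.

If $T$ acts non-trivially on $X/B$ and $s_0$ is large, Theorem \ref{char} provides a coset moved by every $g_i$ with $i>1$. Projecting the relation to the corresponding summand of $M$ gives $a_1=0$. Hence $T\le B$. Now $T$ acts non-trivially on $M_0$, and projecting to $M_0$ gives a relation among those $g_i$ which lie in $B$, still with $a_1\ne0$. From now on we consider only these $g_i$, and we apply Lemma \ref{three} to the image of $B$ in $\GL(M_0)$. In case (a), $T_0$ acts trivially on $M_0$, and hence on $M$ since $T_0\lhd X$. It remains to exclude (b) and (c).

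\smallskip
In case (b), commutation defines a $B$-invariant non-degenerate alternating form on the $\F_r$-space $U=R/Z$. By Lemma \ref{rank}, we may assume $\dim[U,g_i]>6N+2$ for $i>1$. We choose vectors $v_i\in U$, $i>1$, successively, so that the $v_i$ and $v_i^{g_i}$ span a totally isotropic subspace and the differences $v_i^{g_i}-v_i$ are linearly independent. Let $E$ be the span obtained before step $i$, so $\dim E\le2N$. By Warning's theorem, a proportion at least $r^{-4N-2}$ of the vectors $v$ satisfy $v,v^{g_i}\in E^\perp$ and $(v,v^{g_i})=0$. The vectors with $v^{g_i}-v\in E$ form a subspace of codimension greater than $4N+2$. So $v_i$ can be chosen.

The preimage $D\le R$ of the resulting subspace is abelian, of order invertible in $K$. The group $R$ permutes transitively the linear characters of $D$ extending the central character of $M_0$, so all of them occur in $M_0$. Let $d_i\in D$ lift $v_i$. The elements $d_i^{-1}d_i^{g_i}$ are independent modulo $Z$, so one of these characters is non-trivial on each of them. Lemma \ref{weight} gives $a_1=0$, a contradiction.

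\smallskip
In case (c), by Lemma \ref{rank} we may assume that each $g_i$ with $i>1$ moves more than $4N$ of the quasisimple factors of $R$. So we can choose factors $L_{(i)}$ such that all the $L_{(i)}$ and $L_{(i)}^{g_i}$ are distinct. Choose non-central $d_i\in L_{(i)}$ of order invertible in $K$, and let $D$ be the abelian group generated by all $d_i$ and $d_i^{g_i}$. A simple submodule of $M_0|_R$ is a tensor product of faithful simple modules for the factors, and $d_i$ has at least two eigenvalues on its own tensor factor. So $D$ has a common eigenvector on which, for each $i$, the eigenvalues of $d_i$ and $d_i^{g_i}$ differ. Again Lemma \ref{weight} gives a contradiction.
\end{proof}

In the linear case, we regard every subspace of $V$ as totally singular and every invertible linear map as an isometry.

\begin{lem}\label{extend}
Let $F$ be a group of at most $N$ projective transformations of $V$ represented by isometries $\tilde f$, and let $\cA\subseteq\End(V)$ be the algebra spanned by the $\tilde f$. Let $W$ be an $\cA$-invariant totally singular subspace of dimension $d$. Let $\cB\subseteq\cA$ be a subspace whose non-zero elements have rank greater than $2d+3N+2$. Then there is $v\in V$ such that $W+\cA v$ is totally singular and $bv\notin W$ for all non-zero $b\in\cB$.
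\end{lem}

\begin{proof}
For the first condition it suffices that $v$ be singular, that $v\perp W$, and that $(v,\tilde fv)=0$ for all $f$. By Warning's theorem, applied over the subfield of index $2$ in the unitary case, this holds for a proportion at least $Q^{-d-2N-2}$ of all vectors. For each of the fewer than $Q^N$ non-zero $b\in\cB$, the proportion of $v$ with $bv\in W$ is less than $Q^{-d-3N-2}$.
\end{proof}

Now let $F\ne1$ and $g_f$ be as in Theorem \ref{indep}, with $s_0$ sufficiently large in terms of $N$. Fix $k\ge\max(n_0,3)$, depending only on $N$, with $2^{\gamma k}>N$. Apply Lemma \ref{extend} $k$ times for each $f\ne1$, with $\cB$ the span of $1$ and $\tilde f$. We obtain an $F$-invariant totally singular subspace $W$ of dimension at most $kN^2$, and vectors $v_{f,i}\in W$ such that
\begin{equation}\label{vectors}
\text{the vectors }v_{f,i},\ \tilde fv_{f,i}\quad(1\ne f\in F,\ 1\le i\le k)\text{ are linearly independent.}
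\end{equation}
In particular, each $f\ne1$ has support at least $k$ on $W$.

Let $P\le S$ be the stabilizer of $W$. Let $A\lhd P$ be the image of the group of isometries acting trivially on $V/W$ and on $W^\perp$, where $W^\perp$ means $W$ in the linear case. Then $A$ is an elementary abelian $p$-group, central in $O_p(P)$. A Levi complement $L$ of $P$ has a normal subgroup $L_0$ which is a central quotient of $\SL(W)$. The linear characters of $A$ are parametrized by tuples of linear forms on $W$, or by quadratic, alternating, or Hermitian forms on $W$. As $\dim W\ge3$, no non-trivial one is fixed by $L_0$.

Since $\ZB(T/T_0)$ has order prime to $p$, we identify $p$-subgroups of $S$ with their unique lifts to $T/T_0$. The group $\Ker\,\pi$ centralizes $T/T_0$, so $g_f$ normalizes $A$ and acts on it as $f$ does.

\begin{proof}[Proof of Theorem \ref{indep}]
We may extend scalars and assume $F\ne1$. The perfect group $T$ acts non-trivially on $M$, and so on some simple subquotient; thus we may assume that $M$ is simple. Suppose that $\sum a_fg_f=0$ is a non-trivial relation on $M$. After translating, $g_1=1$ and $a_1\ne0$. By Proposition \ref{reduce}, $M$ is an $X/T_0$-module. Its kernel in $T/T_0$ is central, so some non-trivial linear character of $A$ occurs in $M$.

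Let $Y\le P$ consist of the elements which act on $W$ as elements of $\PSL(W)$. As $F$ is perfect, $F\le Y$. Let $\Omega$ be a $Y$-orbit of non-trivial characters of $A$ occurring in $M$, and let $J\ge O_p(P)$ be the kernel of $Y$ on $\Omega$. If $J$ mapped onto $\PSL(W)$, then $J\ge[J\cap L,L_0]=L_0$, which is impossible. So Theorem \ref{char} applies to $Y\to\PSL(W)$ and $\Omega$, and it gives $\fpr(f,\Omega)\le2^{-\gamma k}<1/N$ for $f\ne1$. Some $\lambda\in\Omega$ is therefore moved by every $f\ne1$. Lemma \ref{weight} with $D=A$ gives $a_1=0$, a contradiction.\end{proof}

In characteristic $p$, relations do occur, but they have a consequence that behaves well under tensor products. The elimination argument used below, with commuting conjugates, is in the spirit of \cite{BHPS}.

\begin{prop}\label{defining}
Let $\mathrm{char}\,K=p$, and let $F$ and $g_f$ be as above. There are $u_1,\ldots,u_{2N}\in S$, generating an elementary abelian group of order $p^{2N}$, with the following property. If the $g_f$ are linearly dependent on a simple $KX$-module $M$, then $T_0$ acts trivially on $M$, and $\prod_{i\in I}(u_i-1)$ annihilates $M$ whenever $|I|\ge N$.
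\end{prop}

\begin{proof}
If $V$ carries a form and $v,v'$ span a totally singular plane, define
$$u(v,v')\colon x\mapsto x+(x,v)v'-\epsilon(x,v')v,$$
with $\epsilon=-1$ in the symplectic case and $\epsilon=1$ otherwise. In the linear case, for $v\in V$ and $v'\in V^*$ with $v'(v)=0$, define $u(v,v')\colon x\mapsto x+v'(x)v$. In all cases $u(v,v')$ defines an element of $S$, and $hu(v,v')h^{-1}=u(hv,hv')$ for every isometry $h$.

Call a list of pairs $(v_j,v_j')$ \emph{independent} if all its entries together are a basis of a totally singular subspace. In the linear case, we require instead that the $v_j$ be linearly independent and that the $v_j'$ be linearly independent and vanish on all the $v_j$. Since $n\ge s_0$ is large, independent lists of any given length at most $4N$ exist. By Witt's lemma, any two of the same length are conjugate under the matrix group of $S$. Fix an independent list $(x_i,x_i'),(y_i,y_i')$, $1\le i\le2N$, and put $u_i=u(x_i,x_i')^{-1}u(y_i,y_i')$. These elements generate an elementary abelian group of order $p^{2N}$.

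By \eqref{vectors}, there are pairs $(v_f,v_f')$ for $f\ne1$, with $z_f:=u(v_f,v_f')\in A$, such that the list of all $(v_f,v_f')$ and $(\tilde fv_f,\tilde fv_f')$ is independent. In the linear case, the $v_f'$ are found by repeating the construction of \eqref{vectors} in $(V/W)^*$, where every $f\ne1$ has support at least $s_0-\dim W$.

Now $T_0$ acts trivially on $M$ by Proposition \ref{reduce}, and we may normalize the relation so that $g_1=1$ and $a_1\ne0$. Consider any relation $\sum_{h\in F}c_hg_h=0$ on $M$ with coefficients $c_h$ in the commutative algebra $KA$. Multiplying it on the right by $z_f$, and on the left by $fz_ff^{-1}$, and subtracting, we get
$$\sum_hc_h\,(hz_fh^{-1}-fz_ff^{-1})\,g_h=0.$$
The term $h=f$ has disappeared. Doing this for each $f\ne1$ in turn leaves $a_1\prod_{f\ne1}(z_f-fz_ff^{-1})=0$. So $\prod_{f\ne1}(w_f-1)$ annihilates $M$, where
$$w_f=u(v_f,v_f')^{-1}u(\tilde fv_f,\tilde fv_f').$$
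Any list of $|F|-1$ distinct $u_i$ is conjugate under $S$ to the list $(w_f)$, and the proposition follows.
\end{proof}

\section{Linear relations in bounded rank}

The result of this section, Theorem \ref{bounded}, is the analogue of Theorem \ref{indep} in which the field is large instead of the support. We move a given relation into a Borel subgroup, one Bruhat cell at a time. It is then ruled out by the following recurrence lemma, whose proof uses the calculus of polynomial maps to nilpotent groups developed in \cite{Le}.

\begin{lem}\label{recur}
Given a prime $p$ and $m,d,k\ge1$, the following holds for every finite $\F_p$-space $E$ of sufficiently large dimension. Let $P_1,\ldots,P_k$ map $E$ to the upper unitriangular $m\times m$ matrices over $\overline\F_p$, with $P_i(0)=1$ and with entries which are polynomials of degree at most $d$ in the coordinates of $E$. Suppose that the group generated by their values acts on a vector space $M\ne0$ over an algebraically closed field of characteristic different from $p$. Then for some non-zero $x\in E$, the elements $P_1(x),\ldots,P_k(x)$ fix a common non-zero vector.
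\end{lem}

\begin{proof}
For a map $P$ from an $\F_p$-space to unitriangular matrices, put
$$\partial_hP(x)=P(x)^{-1}P(x+h)=1+P(x)^{-1}(P(x+h)-P(x)).$$
Say that $P$ has level $e\ge0$ if its $(i,j)$ entry has degree at most $d(j-i)-e$ for all $i<j$, where an entry of negative degree is zero. Maps of level $0$ form a group, and the formula shows that $\partial_h$ raises the level by $1$. So any $dm$ operators $\partial_h$ send a map of level $0$ to the constant map $1$.

Define sets $\cW_j$ of maps of level $0$ on $E^j$ as follows. The set $\cW_1$ consists of the $P_i(x_1)$, and $\cW_{j+1}$ consists of the $w^p$ and $[w,P_i(x_{j+1})]$ with $w\in\cW_j$. The values of maps in $\cW_j$ vanish on the first $j-1$ superdiagonals, so $\cW_m=\{1\}$.

Suppose we have subspaces $E'\subseteq E$ and $0\ne M'\subseteq M$ such that $M'$ is invariant under all $P_i(E')$, and the values of $\cW_{j+1}$ on $(E')^{j+1}$ act trivially on $M'$. This holds for $j=m-1$ with $E'=E$ and $M'=M$. The values of $\cW_j$ on $(E')^j$ then act on $M'$ as operators of order dividing $p$ which commute with all $P_i(E')$, hence with each other. Let $M''$ be a common eigenspace for them; it is invariant under all $P_i(E')$. The eigenvalue of $w(x)$ on $M''$ is $\zeta^{\varphi_w(x)}$, where $\zeta$ is a primitive $p$-th root of unity and $\varphi_w\colon(E')^j\to\F_p$. We have $\varphi_w(0)=0$, and all $dm$-fold differences of $\varphi_w$ vanish, so $\varphi_w$ is a polynomial of degree less than $dm$.

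If $\dim E'$ is large enough, there is a subspace $E''\subseteq E'$ of any prescribed dimension such that all $\varphi_w$ vanish on $(E'')^j$. Indeed, to enlarge such a subspace $E_0$, we need a non-zero $x$ in a complement of $E_0$ with
$$\varphi_w(y_1+c_1x,\ldots,y_j+c_jx)=0\quad\text{for all }w\in\cW_j,\ y_i\in E_0,\ c_i\in\F_p.$$
These equations have the solution $x=0$, and their number is bounded in terms of $\dim E_0$ and $p,m,k$. So Warning's theorem applies. Now $(E'',M'')$ satisfies our hypothesis with $j$ in place of $j+1$. Continuing down to $\cW_1$ proves the lemma.
\end{proof}

\begin{theorem}\label{bounded}
Fix a prime $p$ and integers $r$ and $N$. The following holds for all sufficiently large quasisimple groups $S$ of Lie type in characteristic $p$ and of rank at most $r$. If $\mathrm{char}\,K\ne p$ and $S$ acts non-trivially on a $KS$-module $M$, then any $N$ elements of $S$ which are distinct modulo $\ZB(S)$ act on $M$ as linearly independent operators.
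\end{theorem}

\begin{proof}
We may assume that $K$ is algebraically closed and that $S=\mathbf G^\Phi$, where $\mathbf G$ is simple and simply connected and $\Phi$ is a Steinberg endomorphism; see \cite{Ca}. Let $\mathbf B=\mathbf U\mathbf T$ be a $\Phi$-stable Borel subgroup with $\Phi$-stable maximal torus $\mathbf T$. In this proof $B=UT$ denotes its group of fixed points. On the character lattice $X(\mathbf T)$, the map $\Phi$ acts as $q$ times an isometry of order $\delta\le3$, where $q$ is large. Let $\alpha$ be the highest root and $\mathbf X_\alpha$ its root subgroup. ``Bounded'' will mean bounded in terms of $p$, $r$, and $N$.

Suppose that $a=\sum a_ig_i$ annihilates $M$, with $g_1=1$, $a_1\ne0$, and the other $g_i$ non-central. The normalizer $P$ of $\mathbf X_\alpha$ in $S$ is a proper subgroup. By Gluck's bound $|\chi(g)|/\chi(1)=O(q^{-1/2})$ for non-central $g$ and non-trivial $\chi$ \cite{Gl}, each $g_i\ne1$ fixes less than $1/N$ of the points of $S/P$. So after conjugating $a$, we may assume that every $g_i\ne1$ lies outside $P$, that is, in a Bruhat cell $BwB$ with $w\alpha\ne\alpha$.

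\smallskip
(i) We remove these cells one at a time. For $R\le U$, put $e_R=|R|^{-1}\sum_{x\in R}x$. Let $w$ index one of the cells, with representative $n_w\in S$. For $t\in T$, put $t'=n_w^{-1}t^{-1}n_w$. Each element of $BwB$ has the form $g=xny$ with $x,y\in U$ and $n\in n_wT$, and
$$tgt'=(txt^{-1})\,n\,(t'^{-1}yt').$$
Let $R\le U$ be generated by the elements $x$, $y$, $txt^{-1}$, $t'^{-1}yt'$ arising from those $g\in BwB$ which occur in $a$. Replace $a$ by
$$e_R(tat'-a)e_R.$$
The new element annihilates $M$, involves no new cells, and has no component in $BwB$. The image under $KB\to KT$ of its component in $KB$ has been multiplied by $h-1$, where $h=tt'$. Since $U$ has bounded class and exponent, $|R|$ is bounded, and so is the number of terms of the new element.

We have $\alpha(h)=(\alpha-w\alpha)(t)$. The characters of $\mathbf T$ that are trivial on $T$ form the lattice $(\Phi-1)X(\mathbf T)$, whose non-zero vectors have length at least a constant times $q-1$. So $\alpha-w\alpha$ takes arbitrarily many values on $T$ as $q$ grows. We can therefore choose the successive elements $h_1,\ldots,h_m$ so that $\alpha(\prod_{j\in I}h_j)\ne1$ for all non-empty $I$. In the end we have an element $b\in KB$, with a bounded number of terms, which annihilates $M$ and whose image in $KT$ is
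$$\bar b=a_1\prod_{j=1}^m(h_j-1).$$
Write the group elements occurring in $b$ as $tu$ with $t\in T$ and $u\in U$. Let $R$ now be generated by these elements $u$, say $u_1,\ldots,u_k$. Then $\bar b$ annihilates the space $M^R$ of $R$-fixed vectors.

\smallskip
(ii) The $\Phi$-orbit of $\mathbf X_\alpha$ consists of one or two root subgroups, which are central in $\mathbf U$. Let $Z\ne1$ be the group of $\Phi$-fixed points in their product. It projects injectively to $\mathbf X_\alpha$. So any $h\in T$ with $\alpha(h)\ne1$ fixes no non-trivial element of $Z$, and hence no non-trivial character of $Z$. Since $Z$ acts non-trivially on $M$, some non-trivial character of $Z$ has a non-zero weight space $M'$, and $M'$ is $U$-invariant.

Let $\mu$ be the sum of the positive coroots. For non-zero $x$ in the field $E$ with $q^\delta$ elements, put
$$\lambda(x)=\prod_{i=0}^{\delta-1}\Phi^i(\mu(x))\in T.$$
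The map $\Phi$ takes positive roots to $p$-power multiples of positive roots. So for every positive root $\beta$, the value $\beta(\lambda(x))$ is a product of a bounded positive number of factors $x^{p^j}$, each of which is $\F_p$-linear in $x$. Consequently, in a fixed faithful representation of $\mathbf G$ in which $\mathbf U$ is unitriangular, the maps
$$P_i(x)=\lambda(x)u_i\lambda(x)^{-1},\qquad P_i(0)=1,$$
have polynomial entries of bounded degree. By Lemma \ref{recur}, $\lambda(x)R\lambda(x)^{-1}$ fixes a non-zero vector of $M'$ for some $x\ne0$. Translating by $\lambda(x)^{-1}$, we obtain $0\ne v\in M^R$ on which $Z$ acts by a non-trivial character $\psi$.

For non-empty $I$, the vector $(\prod_{j\in I}h_j)v$ has weight different from $\psi$. So the component of $\bar bv$ of weight $\psi$ is $\pm a_1v\ne0$. This contradicts (i).
\end{proof}

\section{Kegel covers, and proof of Theorem \ref{main}}

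Throughout this section, $G$ is an infinite simple locally finite group and $\mathrm{char}\,K=\ell>0$. The main remaining task is to construct an ideal when the Kegel factors are classical of characteristic $\ell$, and this is done in Proposition \ref{elltype}.

We use two elementary facts. First, if a Kegel cover is a union of finitely many subfamilies, then one of them is a Kegel cover. Second, every finite subgroup of $G$ lies in a finite perfect subgroup. Indeed, $G$ has a non-abelian Kegel factor, so it has a non-trivial finite perfect subgroup, whose conjugates generate $G$. The next lemma is well known (see \cite{Ha}).

\begin{lem}\label{finitary}
Suppose that $G$ is not finitary. Then every Kegel cover has a subcover whose factors are all alternating or all classical. Given a Kegel cover with classical factors, a finite $F\le G$, and $s_0$, there is a factor in which $F$ embeds so that its non-trivial elements have support at least $s_0$.
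\end{lem}

\begin{proof}
Simple groups which are neither alternating nor classical have faithful projective representations of bounded degree. So if either claim fails, there are a Kegel cover, faithful projective representations $V_j$ of its factors over algebraically closed fields, and an element $f\ne1$ whose support on the $V_j$ is bounded.

Take an ultrafilter containing, for each finite $E\le G$, the set of indices of the factors in which $E$ embeds. Then $G$ acts faithfully and projectively on the ultraproduct $V$ of the $V_j$. The elements having a lift $\tilde g$ with $\tilde g-1$ of finite rank form a normal subgroup containing $f$, which must be $G$. If $\dim V$ is infinite, such lifts are unique and form a finitary representation. Otherwise $G$ acts faithfully on the finite-dimensional space $\End(V)$. Both cases contradict the hypothesis.
\end{proof}

\begin{lem}\label{ideal}
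Let $0\ne a\in\F_\ell G$ and $g\in G$. Suppose that for every finite subgroup $H$ containing $g$ and the elements occurring in $a$, there is an $\F_\ell H$-module which is annihilated by $a$ but not by $g-1$. Then $KG$ is not almost simple.
\end{lem}

\begin{proof}
If $g-1\in KG\,a\,KG$, then $g-1\in KH\,a\,KH$ for some such $H$. Extending the scalars of the given module to $K$ shows that this is impossible. So the non-zero ideal generated by $a$ does not contain $\omega(KG)$.
\end{proof}

The following argument adapts the way in which regular orbits are used in \cite{DM} to change the factors of a Kegel cover.

\begin{lem}\label{change}
Suppose that $G$ has a Kegel cover with classical factors, but none whose factors are classical of characteristic different from $\ell$. Then there is a finite $F\le G$ such that, whenever $F$ embeds in a factor of the given cover, the lifts of its elements are linearly dependent on the natural module.
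\end{lem}

\begin{proof}
Suppose not, and let $F\le G$ be any finite subgroup. Embed $F$ in a simple group $S'=\PSL_k(p)$ with $p\ne\ell$. Put $m=|S':F|$ and $\kappa=2|S'|+3|F|+2$. Centralizers of non-trivial elements have infinite index in $G$, and by B.~H.~Neumann's lemma $G$ is not a finite union of cosets of subgroups of infinite index. So there are $g_0,\ldots,g_{\kappa^2}\in G$ in distinct double cosets $FgF$, each satisfying $F\cap F^{g_i}=1$. By assumption, the group $E$ generated by $F$ and the $g_i$ embeds in a factor $S=H/J$ so that the lifts of its elements are linearly independent on the natural module $V$.

Let $\cA$ be the span of the lifts of $F$, and let $0\ne a\in\cA$. The operators $a\tilde g_ia$ are non-trivial combinations of lifts of disjoint subsets of $E$, so they are linearly independent. They lie in $\Hom(V/\Ker\,a,aV)$, so $a$ has rank greater than $\kappa$. Applying Lemma \ref{extend} $m$ times with $\cB=\cA$, we obtain a totally singular subspace $W$ with a basis $\{\tilde fv_i\mid f\in F,\ 1\le i\le m\}$. The group $F$ permutes semiregularly the set $\Delta$ of lines spanned by these vectors. So we may identify $\Delta$ with $S'$ in such a way that $F$ acts by left multiplication.

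As $\dim V>2\dim W+2$, the stabilizer of $W$ in $S$ induces at least $\PSL(W)$. Hence the stabilizer of $\Delta$ in $H$ induces a group containing $\Alt(\Delta)\ge S'$. Let $H'\le H$ be the preimage of $S'$, and let $J'$ be the kernel of $H'\to S'$. Then $F$ embeds in the factor $H'/J'\cong S'$. As $F$ varies, these pairs form a Kegel cover of the excluded kind.
\end{proof}

\begin{prop}\label{elltype}
Suppose that $G$ is not finitary and has a Kegel cover whose factors are classical of characteristic $\ell$, but none whose factors are classical of characteristic different from $\ell$. Then $KG$ is not almost simple.
\end{prop}

\begin{proof}
Take $F$ as in Lemma \ref{change}. Enlarging it, we may assume that it is perfect and non-trivial; put $N=|F|$. By Lemma \ref{finitary}, $F$ embeds in a factor $S=E/J$ with supports large enough for Proposition \ref{defining}. The Steinberg module $\mathsf{St}$ of $S$ over $\F_\ell$ is absolutely simple, and it is free over every $\ell$-subgroup of $S$. Regard it as an $E$-module, and let $e\in\F_\ell E$ be a primitive idempotent with $e\,\mathsf{St}\ne0$. Then $e$ annihilates every finite-dimensional $\overline\F_\ell E$-module which does not have $\mathsf{St}$ as a composition factor.

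Let $H\ge E$ be finite, and embed $H$ in a factor of the cover, with natural module $V'$. Then $H$ acts faithfully on $\End(V')$ by conjugation. By Lemma \ref{ideal}, it suffices to show that $e$ annihilates $\End(V')$.

Let $X\le\GL(V')$ be the preimage of $E$ in the matrix group, and let $\pi$ be the composite $X\to E\to S$. By the choice of $F$, lifts $g_f\in X$ of the elements of $F$ are linearly dependent on $V'$, and so on each composition factor of the $X$-module $V'\otimes\overline\F_\ell$. Let $M$ and $M'$ be two such factors. By Proposition \ref{defining}, they are $X/T_0$-modules annihilated by every product of $N$ distinct elements $u_i-1$. The same holds for the dual $M'^*$, because $u_i^{-1}-1=-u_i^{-1}(u_i-1)$. On $M\otimes M'^*$, the element $u_i-1$ acts as
$$(u_i-1)\otimes u_i+1\otimes(u_i-1).$$
When we expand $\prod_{i=1}^{2N}(u_i-1)$, every term has at least $N$ factors $u_i-1$ on one side. So this product annihilates $M\otimes M'^*$. It is a non-zero element of the group algebra of $\langle u_1,\ldots,u_{2N}\rangle$, so it does not annihilate $\mathsf{St}$. Hence $\mathsf{St}$ is not a composition factor of any $M\otimes M'^*$, and $e$ annihilates $\End(V')$.
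\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $G$ has a non-trivial proper normal subgroup $G_0$, the kernel of $KG\to K[G/G_0]$ is a fourth ideal. So we may assume that $G$ is simple.

\smallskip
(a) Suppose that (i) or (ii) holds, and that $I\ne0$ is an ideal not containing $\omega(KG)$. Then $G$ acts faithfully on $M=KG/I$. Choose a finite perfect $F\le G$ with $I\cap KF\ne0$, so that the elements of $F$ are linearly dependent on $M$.

In case (ii), Lemma \ref{finitary} embeds $F$ in a classical factor $H/J$ of characteristic different from $\ell$, with supports as large as we wish. Theorem \ref{indep} with $X=H$ gives a contradiction.

In case (i), $F$ lies in arbitrarily large finite quasisimple subgroups $S\le G$ of Lie type, of bounded rank and of fixed characteristic $p\ne\ell$, with $F\cap\ZB(S)=1$. If $G$ is of Lie type, take the groups of the same type over finite subfields. If $G$ is finitary classical, take the classical groups over finite subfields on a fixed finite-dimensional non-degenerate subspace, large enough to support $F$ and to contain a non-zero $F$-fixed vector. Now Theorem \ref{bounded} gives a contradiction.

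\smallskip
(b) Suppose that $G$ is finitary and (i) fails. Assume first that $G$ is alternating, or finitary classical over a finite field. Then $G$ acts faithfully on a vector space $V$ over a finite field $k$, and for each $m$ it contains a subgroup $F\cong\mathsf A_m$ with $\dim[V,F]\le2m$. The orbits of $F$ on $V$ have size at most $|k|^{2m}$. For large $m$, the group $F$ has irreducible complex characters of degree greater than $|k|^{2m}$, since it has order $m!/2$ and at most $2^m$ classes. The sum of their central idempotents lies in $\Q F$ and annihilates the permutation module $\Q[V]$. A rational multiple of it has coprime integer coefficients. Its reduction modulo $\ell$ is non-zero and annihilates $\F_\ell[V]$, so Lemma \ref{ideal} applies.

Otherwise $G$ is defined over an infinite field of characteristic $\ell$. Let $V$ be a faithful finite-dimensional module in characteristic $\ell$ if $G$ is of Lie type, and the natural module if not. The center of a long root subgroup is an infinite elementary abelian $\ell$-group $U$, and $\omega(\F_\ell U)^dV=0$ for some $d$. For independent $u_1,\ldots,u_d\in U$, the product $\prod(u_i-1)$ is non-zero and annihilates $V$. Again Lemma \ref{ideal} applies.

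\smallskip
(c) Suppose that $G$ is not finitary and (ii) fails. If some Kegel cover has no alternating factor, then by Lemma \ref{finitary} it has a subcover with classical factors. Since (ii) fails, it has a further subcover whose factors have characteristic $\ell$, and Proposition \ref{elltype} applies.

Otherwise $G$ is of $1$-type. By the theorem of Leinen and Puglisi \cite{LP}, the group algebra of such a group over any field of characteristic zero has at least four ideals. So $\Q G$ has an ideal $I\ne0$ not containing $\omega(\Q G)$, and $G$ acts faithfully on $\Q G/I$. Choose $a\in I$ with coprime integer coefficients, and $1\ne g\in G$ of order prime to $\ell$. If $H$ is finite and contains $g$ and the elements occurring in $a$, then the lattice $\Z H/(I\cap\Z H)$ is annihilated by $a$, and $g$ acts on it non-trivially. As $g$ has order prime to $\ell$, both statements remain true modulo $\ell$. Lemma \ref{ideal} completes the proof.
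\end{proof}

\section{Further applications}

Theorem \ref{main} shows that the answer to Kaplansky's question depends on the field in a very restricted way.

\begin{cor}
Let $G$ be an infinite locally finite group. The set of primes $\ell$ for which $\F_\ell G$ is almost simple is empty, or omits exactly one prime, or contains all primes. Moreover, $KG$ is almost simple for every field $K$ if and only if $G$ is simple of $\infty$-type.
\end{cor}

\begin{proof}
For fields of positive characteristic, both statements follow from Theorem \ref{main} and the division into types. If $G$ is of $\infty$-type and $\mathrm{char}\,K=0$, part (a) of the proof of Theorem \ref{main} applies without change, since Theorem \ref{indep} allows characteristic zero.
\end{proof}

We end with a non-finitary group for which exactly one prime is omitted.

\begin{exa}
{\em Let $G$ be the union of the simple groups $\SL_{2^i}(2)$, $i\ge2$, under the embeddings $g\mapsto\mathrm{diag}(g,g)$. The support of each non-trivial element tends to infinity with $i$, so $G$ is not finitary, by Lemma \ref{rank}. Hence $KG$ is almost simple whenever $K$ has odd characteristic. In characteristic $2$ it is not, because any linear relation among the matrices of $\SL_4(2)$ persists on all the natural modules, and Lemma \ref{ideal} applies.}
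\end{exa}

\end{document}
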